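# The full Γ-limit of the vanishing viscosity cost for one-dimensional scalar conservation laws

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mariani and Sire proved a Γ-liminf inequality for the cost of controlling a conservation law with small viscosity $\varepsilon(-\partial_{xx})^s$, $1/2<s\le1$. They left the Γ-limsup inequality open, as it was even for $s=1$. We prove full Γ-convergence for every bounded Lipschitz flux, every $L^2$ datum, and the sharp range $1/2\le s\le1$. We also show that the entropy production of every solution of finite cost is concentrated on countably many Lipschitz curves, with no smoothness or nonlinearity assumption on the flux.

## 1. Introduction

### Setting

We use the setting of [MS]. Let $\mathbb T=\mathbb R/\mathbb Z$ and $Q=(0,T)\times\mathbb T$. Let $f$ be $L$-Lipschitz, $L>0$, with $|f|\le F$. Fix $u_0\in L^2(\mathbb T)$ and $1\le p<2$. Give $\mathcal X=C([0,T];H^{-1})\cap L^p(Q)$ its norm topology. We abbreviate $L^2(0,T;H^s(\mathbb T))$ to $L^2H^s$, and similarly for other spaces.

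Put $\Lambda=(-\partial_{xx})^s$ and $\|w\|_{\pm s}=\|\Lambda^{\pm1/2}w\|_{L^2}$, with $\|w\|_{-s}=\infty$ unless $w$ has mean zero. The control cost is
$$I_\varepsilon(w)=\frac1{2\varepsilon}\int_0^T\big\|w_t+f(w)_x+\tfrac\varepsilon2\Lambda w\big\|_{-s}^2\,dt$$
if $w\in L^2H^s\cap CL^2$ and $w(0)=u_0$, and $+\infty$ otherwise.

Consider the Kruzhkov pairs
$$\eta_v(w)=\tfrac12|w-v|,\qquad \psi_v(w)=\tfrac12\operatorname{sgn}(w-v)(f(w)-f(v)).$$
The entropy production of a weak solution $u\in\mathcal X$ of $u_t+f(u)_x=0$ is
$$\varrho_u=\partial_t\eta_v(u)+\partial_x\psi_v(u)\in\mathcal D'(Q\times\mathbb R_v).$$
Set $I(u)=\varrho_u^+(Q\times\mathbb R)$ if $u$ is a weak solution, $u(0)=u_0$, and $\varrho_u$ is a Radon measure. Set $I(u)=+\infty$ otherwise.

This is the functional of Jensen–Varadhan type in [MS]. There, $\varrho_u$ is also required to represent the production of every entropy with bounded second derivative. This is automatic, since we show that $I(u)<\infty$ forces $u\in L^\infty L^2$ and $|\varrho_u|(Q\times\mathbb R)<\infty$.

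### Previous results

Mariani and Sire [MS] proved $\Gamma\text{-}\liminf I_\varepsilon\ge I$ for $1/2<s\le1$. They also proved equicoercivity when $f$ is affine on no interval.

For $s=1$, in a model on the line with variable coefficients, these facts are due to Bellettini, Bertini, Mariani and Novaga [BBMN]. For nondegenerate $C^2$ fluxes, they constructed recovery sequences for a class of "entropy-splittable" solutions, and left the general case open. Poliakovsky [P] obtained upper bounds for related functionals in a BV setting. For the totally asymmetric exclusion process, Quastel and Tsai [QT] proved a full large deviation principle. Its rate is the relaxation of the Jensen–Varadhan functional from a class of elementary solutions.

The obstacle is that solutions of finite cost need not be BV. Following the structure theory of [DOW1], concentration of the entropy production on curves was proved for bounded solutions in three settings:

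- entropy solutions with smooth flux, by Bianchini and Marconi [BM];
- finite-entropy solutions of Burgers' equation, by Marconi [M];
- quasi-entropy solutions with nondegenerate $C^2$ flux, by Ancona, Marconi and Talamini [AMT].

### New results

**Theorem A.** *Let $f$ be bounded and Lipschitz, $u_0\in L^2(\mathbb T)$, and $1/2\le s\le1$.*

1. *$I_\varepsilon$ Γ-converges to $I$ on $\mathcal X$.*
2. *If $I(u)<\infty$, then $u\in C([0,T];L^2)$, and there are $w_\varepsilon\to u$ in $C([0,T];L^2)$ with $I_\varepsilon(w_\varepsilon)\to I(u)$.*
3. *If $f$ is affine on no interval, every sequence with $\varepsilon\to0$ and $\sup I_\varepsilon(w_\varepsilon)<\infty$ is precompact in $\mathcal X$.*

The main new assertion is the existence of a recovery sequence for *every* $u$, including when $s=1$. The liminf inequality and part 3 extend [MS] to the critical exponent $s=1/2$.

The range of $s$ is sharp. Let $s<1/2$, and suppose $f$ is not affine on $[a,b]$. Let $u_0$ equal $a$ on one half of $\mathbb T$ and $b$ on the other. Let $u$ be its translate at the Rankine–Hugoniot speed. Then $I_\varepsilon(u)=\varepsilon T\|u_0\|_s^2/8\to0$, whereas $I(u)=T\int_a^b|f-\text{chord}|>0$.

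**Theorem B.** *Let $f$ be bounded and Lipschitz, and let $I(u)<\infty$. Then $\varrho_u$ is a finite measure of the form*
$$\varrho_u=\sum_i \mathbf 1_{E_i}(t)\,\mathbf 1_{S_i(t)}(v)\,\theta_i(t,v)\,\delta_{\gamma_i(t)}(dx)\,dt\,dv .$$
*The sum is countable, the $\gamma_i$ are Lipschitz, the $E_i$ are Borel, and the $S_i(t)$ are open intervals. For a.e. $t\in E_i$, the function $\theta_i(t,v)=\pm\big(f(v)-\dot\gamma_i(t)v+c_i(t)\big)$ vanishes at the finite endpoints of $S_i(t)$.*

For periodic solutions without source terms, this removes the smoothness, nondegeneracy and boundedness assumptions of [AMT]. That paper also treats measure sources, which we do not. For bounded $u$, Theorem B covers every locally Lipschitz flux, by modifying $f$ outside the range of $u$. We do not treat the variable coefficients of [BBMN].

### Method

We work with the potential $h$ of $u$, which solves $h_t+f(h_x)=0$ almost everywhere. At almost every time, $h$ can violate the viscosity inequalities only at its corners. We force the viscous equation near finitely many corners. A maximum principle then shows that the forced potential stays uniformly close to $h$. Time reversal upgrades this to strong convergence of the derivatives.

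Several ingredients have antecedents. Viscosity inequalities were deduced from small entropy production, for convex flux, in [DOW2]. Time-reversed viscous solutions are used in [BBMN]. Forcing along curves appears for the directed landscape in [DDV]. Lemma 3.5 adapts the critical slope argument of [IM]. Section 2 follows [T, BBMN, MS].

**Conventions.** The mean is conserved, so after a translation we assume it is zero. Objects on $\mathbb T$ are identified with periodic objects on $\mathbb R$. We use two symmetries: *reflection*, $(u,v,f)\mapsto(-u,-v,-f(-\cdot))$, and *time reversal*, $(t,f)\mapsto(T-t,-f)$.

## 2. Sequences of bounded cost

For $s<1$, with $\Delta_z\varphi=\varphi(\cdot+z)-\varphi$, we have
$$\Lambda\varphi(y)=c_s\int_0^\infty\frac{2\varphi(y)-\varphi(y+z)-\varphi(y-z)}{z^{1+2s}}dz,\qquad 
\langle\Lambda\varphi,\chi\rangle=c_s\int_{\mathbb T}\int_0^\infty\frac{\Delta_z\varphi\,\Delta_z\chi}{z^{1+2s}}dz\,dy.\tag{2.1}$$
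For $s=1$, derivatives replace increments in the arguments below.

For $w\in L^2H^s\cap CL^2$ put
$$\mathcal A^\pm_\varepsilon(w;t_1,t_2)=\frac1{2\varepsilon}\int_{t_1}^{t_2}\big\|w_t+f(w)_x\pm\tfrac\varepsilon2\Lambda w\big\|_{-s}^2\,dt.$$
Time reversal exchanges $\mathcal A_\varepsilon^+$ and $\mathcal A_\varepsilon^-$. If $\mathcal A_\varepsilon^+(w;0,T)<\infty$, we write
$$w_t+f(w)_x=\Lambda(\Phi-\tfrac\varepsilon2w),\qquad \mathcal A^+_\varepsilon=\frac1{2\varepsilon}\int\|\Phi\|_s^2\,dt.$$

Since $s\ge1/2$, we have $f(w)_x\in L^2H^{s-1}\subset L^2H^{-s}$, and so $w_t\in L^2H^{-s}$. We may therefore test the equation with $\beta(t,x,w)$, for smooth $\beta$ with bounded first derivatives, and use the chain rule. Indeed, for mollifications $w_n$ of $w$, the functions $\beta(\cdot,w_n)$ converge strongly in $L^2H^s$, while $\partial_tw_n+f(w_n)_x$ converges weakly in $L^2H^{-s}$. Taking $\beta=w$ gives
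$$\tfrac12\|w(\tau)\|_{L^2}^2-\tfrac12\|w(0)\|_{L^2}^2=\int_0^\tau\big(\langle\Lambda\Phi,w\rangle-\tfrac\varepsilon2\|w\|_s^2\big)dt=\mathcal A^+_\varepsilon(w;0,\tau)-\mathcal A^-_\varepsilon(w;0,\tau).\tag{2.2}$$

Call a sequence $(w_\varepsilon)$, $\varepsilon\to0$, *tame* if $\|w_\varepsilon(0)\|_{L^2}$ and $\mathcal A^+_\varepsilon(w_\varepsilon;0,T)$ are bounded. By (2.2), a tame sequence satisfies
$$\sup_t\|w_\varepsilon\|_{L^2}^2+\varepsilon\int\|w_\varepsilon\|_s^2\,dt+\frac1\varepsilon\int\|\Phi_\varepsilon-\tfrac\varepsilon2w_\varepsilon\|_s^2\,dt\le C.\tag{2.3}$$
Its restrictions to subintervals and their time reversals are also tame.

**Lemma 2.1.** *A tame sequence has a subsequence converging in $CH^{-1}$ to a weak solution $u$, along which $\eta_v(w_\varepsilon)\rightharpoonup A_v$ and $\psi_v(w_\varepsilon)\rightharpoonup B_v$, with the following properties. First,*
$$A_v\ge\tfrac12|u-v|,\qquad |B_v|\le F,\qquad (u-v)B_v=(f(u)-f(v))A_v.\tag{2.4}$$
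*Second, $m=\partial_tA+\partial_xB$ is a Radon measure on $Q\times\mathbb R$, and*
$$m^+(Q\times\mathbb R)\le\liminf\mathcal A^+_\varepsilon(w_\varepsilon;0,T).\tag{2.5}$$
*If $f$ is affine on no interval, the subsequence converges in $\mathcal X$.*

*Proof.* Define potentials $g_\varepsilon$, with $g_\varepsilon(0)$ of mean zero, by
$$\partial_xg_\varepsilon=w_\varepsilon,\qquad \partial_tg_\varepsilon=-f(w_\varepsilon)+\partial_x^{-1}\Lambda(\Phi_\varepsilon-\tfrac\varepsilon2w_\varepsilon).$$
The last term is $O(\sqrt\varepsilon)$ in $L^2(Q)$, because $2s-1\le s$. Thus $g_\varepsilon$ is bounded in $L^\infty H^1\cap H^1L^2$, hence precompact in $C(\overline Q)$.

Take a subsequence realizing the liminf, along which $g_\varepsilon\to h$ uniformly and $w_\varepsilon$ generates a Young measure $\nu_{t,x}$. Denote $\nu$-averages by bars. Then $h_x=\bar w=:u$, $h_t=-\bar f$, $A_v=\overline{\eta_v}$ and $B_v=\overline{\psi_v}$. The two inequalities in (2.4) are immediate.

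*The bound (2.5).* Let $\varphi\in C_c^\infty(Q\times\mathbb R)$ with $0\le\varphi\le1$. Test with $\beta=\frac12\int\operatorname{sgn}(w-v)\varphi(t,x,v)\,dv$. We have
$$\Delta_z[\beta(t,\cdot,w_\varepsilon)]=\alpha\,\Delta_zw_\varepsilon+O(\min(z,1))\quad\text{with }0\le\alpha\le1.$$
Also $(\xi_1-\frac\varepsilon2\xi_2)\alpha\xi_2\le\xi_1^2/(2\varepsilon)$ for all real $\xi_1,\xi_2$. So (2.1) and (2.3) give
$$\langle\partial_t\eta_v(w_\varepsilon)+\partial_x\psi_v(w_\varepsilon),\varphi\rangle\le\mathcal A^+_\varepsilon(w_\varepsilon;0,T)+C_\varphi\sqrt\varepsilon .$$
Hence $\langle m,\varphi\rangle$ is at most the right side of (2.5) for all such $\varphi$. It follows that $m$ is a Radon measure satisfying (2.5).

*The identity in (2.4).* Let $(\eta,\psi)$ be a mollification in $v$ of $(\eta_v,\psi_v)$. Testing with $\chi\eta'(w_\varepsilon)$, for $\chi\in C_c^\infty(Q)$, gives
$$\Big|\int_Q\eta(w_\varepsilon)\chi_t+\psi(w_\varepsilon)\chi_x\Big|\le C\big(\|\chi\|_\infty+\sqrt\varepsilon\|\chi_x\|_{L^2}\big).$$
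By density we may take $\chi=\varphi\,(g_\varepsilon-h)$ with $\varphi\in C_c^\infty(Q)$. The right side then tends to zero. Since $w\psi-f\eta$ has linear growth, we obtain $\overline{w\psi-f\eta}=u\bar\psi-\bar f\bar\eta$.

Remove the mollification and use $w\psi_v-f\eta_v=v\psi_v-f(v)\eta_v$. For a.e. $(t,x)$ and all $v$, this yields $(u-v)B_v=(\bar f-f(v))A_v$. Choosing $v=u(t,x)$ gives $\bar f=f(u)$, since $A_u=0$ only if $\nu$ is a Dirac mass. Thus $u$ is a weak solution and (2.4) holds.

*Compactness.* Fix such a point $(t,x)$. For $v>u$ put
$$\tilde A=\overline{(w-v)^+},\qquad \tilde B=\overline{\mathbf 1_{w>v}(f(w)-f(v))},\qquad \sigma=\frac{f(v)-f(u)}{v-u}.$$
Then $\tilde B=\sigma\tilde A$ by (2.4), and $\tilde B'=f'\tilde A'$ a.e. Hence $\sigma'\cdot(\tilde A-(v-u)\tilde A')=0$ a.e. If $\nu$ is not a Dirac mass, the second factor is positive for $v$ slightly above $u$, and $f$ is affine there. So if $f$ is affine on no interval, then $w_\varepsilon\to u$ in measure, and hence in $L^p$. ∎

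Lemma 2.1 proves Theorem A(3). It also proves the Γ-liminf inequality, because $m=\varrho_u$ when $w_\varepsilon\to u$ in $\mathcal X$.

## 3. The corners of the potential

Let $u\in\mathcal X$ be a weak solution. There is $h\in W^{1,1}(Q)$ with $h_x=u$ and $h_t=-f(u)$. It is $F$-Lipschitz in $t$, and continuous in $x$ for a.e. $t$. It therefore has a continuous representative on $\overline Q$.

Throughout this section we assume that some $A\in L^1_{\rm loc}(Q\times\mathbb R)$ and $B$ satisfy (2.4), and that $m=\partial_tA+\partial_xB$ is a Radon measure with $m^+$ finite. This holds for the limits in Lemma 2.1. It also holds, with $m=\varrho_u$, when $I(u)<\infty$.

We write $(q,v)\in D^+h(t,x)$ if
$$h(t',x')\le h(t,x)+q(t'-t)+v(x'-x)+o(|t'-t|+|x'-x|).$$
The letter $K$ denotes a compact interval with rational endpoints and length less than 1. We use two elementary facts.

**(F1)** Suppose two functions are differentiable at a density point $t$ of a set $E$, agree at $t$, and are ordered on $E$ near $t$. Then their derivatives at $t$ agree.

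**(F2)** Let $N_n$ be uniformly bounded Lipschitz functions with $\dot N_n\le C$, converging pointwise to $N$. Then $N-Ct$ is nonincreasing, so $N(t)\le N(0)+\int_0^t\dot N$. Moreover $\dot N\le\limsup\dot N_n$ a.e., by Fatou's lemma on every subinterval.

Put
$$v_-(t,x)=\limsup_{z\downarrow0}\frac{h(t,x+z)-h(t,x)}z,\qquad v_+(t,x)=\liminf_{z\uparrow0}\frac{h(t,x+z)-h(t,x)}z .$$
Call $(t,x)$ a *peak* if $v_-<v_+$. Its *slope interval* is $(v_-,v_+)$, which may be unbounded. A *valley* is a peak of $-h$, and its slope interval is the negative of the slope interval for $-h$. Peaks and valleys are called *corners*. At a valley, $D^+h$ is empty.

**Lemma 3.1.** *The corners in $[0,T]\times\mathbb T$ form a countable disjoint union of graphs $\{(t,\gamma_i(t)):t\in E_i\}$, with $E_i$ Borel and $\gamma_i$ Lipschitz on $[0,T]$. Each graph consists only of peaks or only of valleys. There are Lipschitz functions $\ell_i$ on $[0,T]$ with $\ell_i(t)=h(t,\gamma_i(t))$ on $E_i$.*

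*Proof.* Fix $K$ and rationals $v$ and $c>0$. Consider the points $(t,x)$ with $x\in\operatorname{int}K$ and
$$h(t,y)-h(t,x)\le v(y-x)-c|y-x|\quad\text{for all }y\in K.$$
These countably many σ-compact sets have the set of peaks as their union. Adding the inequalities for two points of one set gives $2c|x-x'|\le2F|t-t'|$. So each set lies on a Lipschitz graph $\gamma$. Take $\ell(t)=\max_{y\in K}[h(t,y)-vy]+v\gamma(t)$. Treat valleys by reflection, and remove overlaps. ∎

Let $\omega_i=1$ for peaks and $\omega_i=-1$ for valleys. Let $S_i(t)$ be the slope interval for $t\in E_i$, and empty otherwise. Define
$$\theta_i(t,v)=\omega_i\big(\dot\ell_i(t)-v\dot\gamma_i(t)+f(v)\big),\qquad 
J^\pm=\sum_i\mathbf 1_{S_i(t)}(v)\,\theta_i^\pm(t,v)\,\delta_{\gamma_i(t)}(dx)\,dt\,dv.$$
Reflection preserves $\theta_i$ and $m$, up to $v\mapsto-v$. Time reversal changes their signs. By (F1), if $\omega_i=1$, then for a.e. $t\in E_i$,
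$$(q,v)\in D^+h(t,\gamma_i(t))\ \Longrightarrow\ v\in\overline{S_i(t)}\ \text{ and }\ q+f(v)=\theta_i(t,v).\tag{3.1}$$

Put $h^{v}=h-vx+f(v)t$ and $M_K(t,v)=\max_Kh^v(t,\cdot)$. Let $O_K\subset(0,T)\times\mathbb R$ be the open set where neither endpoint of $K$ is a maximizer. If $(t,v)\in O_K$, $x$ is a maximizer, and $\partial_tM_K(t,v)$ exists, then
$$(\partial_tM_K(t,v)-f(v),\,v)\in D^+h(t,x).\tag{3.2}$$

Consider a measurable family of nonnegative measures $\mu_{t,v}$ on $\mathbb T$ with $\iint\mu_{t,v}(\mathbb T)\,dt\,dv<\infty$. We say that it *controls* $h$ if, for every $K$,
$$\partial_tM_K(t,v)\le\mu_{t,v}(K)\quad\text{a.e. on }O_K.\tag{3.3}$$
We write $\mu_t=\int\mu_{t,v}\,dv$.

**Lemma 3.2.** *Write $m^+=\mu_{t,v}(dx)\,dt\,dv+m'$, where the $(t,v)$-marginal of $m'\ge0$ is singular. Then $\mu$ controls $h$. Moreover $J^+\le m^+$.*

*Proof.* Let $\mathcal R=[t_1,t_2]\times[v_1,v_2]$ be a small rectangle around a point of $O_K$. Then $h^v(t,x)<M_K(t_1,v)$ for $(t,v)\in\mathcal R$ and $x\in\partial K$. Choose smooth functions as follows:

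- $\beta$ vanishes on $(-\infty,0]$, and $0\le\beta'\le1$;
- $\chi$ decreases from $1$ to $0$ on $[t_1,t_2]$;
- $\phi$ is supported in $(v_1,v_2)$, and $0\le\phi\le1$.

Define $\Psi=\beta'\big(h^v(t,x)-M_K(t_1,v)\big)\chi(t)\phi(v)$ for $(t,v)\in\mathcal R$ and $x\in K$, and extend it by zero. Then $\Psi$ is continuous, $\Psi_t\in L^\infty$ and $\Psi_x\in L^1$. Since $A\in L^1_{\rm loc}$ and $B\in L^\infty$, mollification shows that $\Psi$ is an admissible test function for $m$.

By (2.4), $A\,\partial_th^v+B\,\partial_xh^v=0$ and $A\ge\frac12|\partial_xh^v|$. Therefore
$$m^+(\mathcal R\times K)\ge\int_{\mathcal R}(-\chi')\phi\int_K A\,\beta'\,dx\ge\int_{\mathcal R}(-\chi')\phi\;\beta\big(M_K(t,v)-M_K(t_1,v)\big).$$
The last step uses that a function vanishing on $\partial K$ has total variation at least twice its maximum.

Let $\chi\to\mathbf 1_{[t_1,t_2)}$, $\phi\to1$ and $\beta(r)\to r^+$. We get $\int_{\mathcal R}\partial_tM_K\le m^+(\mathcal R\times K)$. Lebesgue differentiation gives (3.3).

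If $(t,\gamma_i(t))$ is a peak and $v\in S_i(t)$, then $\gamma_i(t)$ is the unique maximizer on every small $K$ around it. For a.e. such $(t,v)$, (3.1)–(3.3) give $\theta_i(t,v)\le\mu_{t,v}(\{\gamma_i(t)\})$ on shrinking $K$. Valleys follow by reflection. The graphs are disjoint, so $J^+\le m^+$. ∎

The next lemma passes from almost every slope to every slope.

**Lemma 3.3.** *If $\mu$ controls $h$, then for a.e. $t$, all $x$, and all $(q,v)\in D^+h(t,x)$,*
$$q+f(v)\le2\sqrt{L\,\mu_t(\{x\})}.\tag{3.4}$$

*Proof.* Call $v$ good if $\mu_{\cdot,v}(\mathbb T)$ is integrable and (3.3) holds at this $v$ for all $K$ and a.e. $t$. Almost every $v$ is good. Fix $K$ and good $v_1<v_2$. For $z\in\operatorname{int}K$ put
$$N_z(t)=\max_{y\in K}\big[h(t,y)-\max\{v_1(y-z),v_2(y-z)\}\big].$$
Let $O$ be the open set of $(t,z)$ for which neither endpoint of $K$ is a maximizer. We claim that, a.e. on $O$,
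$$\dot N_z(t)\le e(t):=-\min_{[v_1,v_2]}f+\mu_{t,v_1}(K)+\mu_{t,v_2}(K).$$

At a.e. $(t,z)$, both partial derivatives of $h$ exist and $h_t=-f(h_x)$. If $z$ is a maximizer, then $h_x(t,z)\in[v_1,v_2]$ and $\dot N_z=h_t(t,z)$, which gives the claim.

Otherwise there is a maximizer on one side of $z$, say the right. Take $K'=[z',\max K]$, with $z'>z$ rational and no maximizer in $[z,z']$. Then $(t,v_2)\in O_{K'}$. By (F1), $\dot N_z=\partial_tM_{K'}(t,v_2)-f(v_2)$, and (3.3) gives the claim.

By continuity in $z$, we conclude that
$$N_z(t)-N_z(t')\le\int_{t'}^te\quad\text{whenever }[t',t]\times\{z\}\subset O.\tag{3.5}$$

By Fubini's theorem, a.e. $t$ has the following property: for a.e. $v'$, it is a Lebesgue point of all the functions $\mu_{\cdot,v'}(K)$. Fix such a $t$ and $(q,v)\in D^+h(t,x)$. Choose good $v_1<v<v_2$ among these values $v'$, and let $0<c<\min(v-v_1,v_2-v)$.

If $K$ is a small enough neighbourhood of $x$, the definition of $D^+h$ gives $(t,x)\in O$ and $N_x(t)=h(t,x)$. It also gives $N_x(t)-N_x(t')\ge(q-c)(t-t')$ for $t'<t$ near $t$. So (3.5) yields $q-c\le e(t)$. Shrinking $K$ and then $c$, we get
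$$q\le-\min_{[v_1,v_2]}f+\mu_{t,v_1}(\{x\})+\mu_{t,v_2}(\{x\}).$$
Averaging over $v_1\in(v-r,v)$ and $v_2\in(v,v+r)$ gives $q+f(v)\le Lr+\mu_t(\{x\})/r$. Optimize in $r$. ∎

**Lemma 3.4.** *The family $\mu^J_{t,v}=\sum_i\mathbf 1_{S_i(t)}(v)\theta_i^+(t,v)\delta_{\gamma_i(t)}$ controls $h$. Hence (3.4) holds with $\mu^J$. In particular, for a.e. $t$, an element $(q,v)\in D^+h(t,x)$ can have $q+f(v)>0$ only at a peak.*

*Proof.* The family is integrable because $J^+\le m^+$. Let $\mu$ be as in Lemma 3.2. Fix $t$ such that $\mu_t$ is finite and (3.1) and (3.4) hold. The set $X_t$ of atoms of $\mu_t$ is countable. Let $v$ avoid the countable set $\{v_\pm(t,x):x\in X_t\}$.

Suppose that $(t,v)\in O_K$ and $\partial_tM_K(t,v)>0$, and let $x$ be a maximizer. By (3.2) and (3.4), $x\in X_t$. Maximality gives $v_-(t,x)\le v\le v_+(t,x)$, and both inequalities are strict by the choice of $v$. So $(t,x)$ is a peak on some graph $i$, with $v\in S_i(t)$. By (3.1), $\partial_tM_K=\theta_i(t,v)\le\mu^J_{t,v}(K)$. Fubini's theorem gives (3.3). ∎

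**Lemma 3.5.** *For a.e. $t\in E_i$, we have $\theta_i(t,\cdot)\le0$ at the finite endpoints of $S_i(t)$.*

*Proof.* We treat the lower endpoint at a peak. Fix $K$ and rationals $v_1<v_2$. Let $E$ be the set of $t\in E_i$ such that $v_1<\inf S_i(t)$, $v_2\in S_i(t)$, and $\gamma_i(t)\in\operatorname{int}K$ is the unique maximizer of $h^{v_2}(t,\cdot)$ on $K$.

Choose $\varphi\in C^1(\mathbb R)$ with $v_1\le\varphi'\le v_2$, $\varphi'(0)=v_1$, and $\varphi'=v_2$ outside $[-1,1]$. The functions
$$N_n(t)=\max_{x\in K}\big[h(t,x)-\tfrac1n\varphi\big(n(x-\gamma_i(t))\big)\big]$$
are equi-Lipschitz. They converge uniformly to a function that equals $\ell_i$ on $E$.

For $t\in E$, the maximizers $x_n$ tend to $\gamma_i(t)$. They differ from $\gamma_i(t)$ because $\varphi'(0)<\inf S_i(t)$. Hence $\mu^J_t(\{x_n\})\to0$ whenever $\mu_t^J$ is finite.

For a.e. $t\in E$ and large $n$, we have $(\dot N_n-v\dot\gamma_i,v)\in D^+h(t,x_n)$ for some $v\in[v_1,v_2]$. By (3.4), (F2) and (F1),
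$$\dot\ell_i\le\max_{v\in[v_1,v_2]}\big(v\dot\gamma_i-f(v)\big)\quad\text{a.e. on }E.$$
That is, $\min_{[v_1,v_2]}\theta_i(t,\cdot)\le0$. There are countably many choices of $(K,v_1,v_2)$, so we may let $v_1,v_2\to\inf S_i(t)$.

For the upper endpoint, exchange the roles of $v_1$ and $v_2$. Valleys follow by reflection. ∎

## 4. Approximate viscous profiles

For $s<1$, let $\Lambda_0$ be the operator in (2.1) with the integral restricted to $0<z<1/4$. Then $\Lambda_0\varphi=-k*\varphi''$, where
$$k(y)=c_s\int_0^{1/4}(z-|y|)^+z^{-1-2s}\,dz.$$
The kernel $k$ is even, nonnegative, integrable and nonincreasing in $|y|$. Also $k(y)\to\infty$ as $y\to0$, because $s\ge1/2$. For $s=1$, put $\Lambda_0=\Lambda$ and $k=\delta_0$. In both cases
$$\hat k\ge0,\qquad \xi^2\hat k(\xi)\le|\xi|^{2s}.\tag{4.1}$$

**Lemma 4.1.** *Let $\vartheta\in C_c((a,b))$. For small $\varepsilon$ there are smooth functions $Y_\varepsilon$ and $\varpi_\varepsilon$ on $\mathbb R$ with $Y_\varepsilon(0)=0$, $0\le\varpi_\varepsilon\le-Y_\varepsilon''$, and*
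$$Y_\varepsilon'=b\ \text{ on }(-\infty,-2\varepsilon^{1/4}],\qquad Y_\varepsilon'=a\ \text{ on }[2\varepsilon^{1/4},\infty),$$
*such that, uniformly on $\mathbb R$,*
$$\tfrac\varepsilon2\Lambda_0Y_\varepsilon=|\vartheta|(Y_\varepsilon')+o(1),\qquad \tfrac\varepsilon2k*\varpi_\varepsilon=\vartheta^+(Y_\varepsilon')+o(1).\tag{4.2}$$

*Proof. Step 1: a resolvent problem.* Let $Y_*(z)=\min(az,bz)$. Choose $0\le\Theta\in C_c^\infty((a,b))$ with $\|\Theta-|\vartheta|\|_\infty\le\sqrt\varepsilon$.

Let $\Sigma_\tau$ be the viscosity solution semigroup of $Y_t=\Theta(Y_z)$. Let $P_\tau=\exp(-\tau\frac\varepsilon2\Lambda_0)$, which is convolution with a centred probability measure of variance $C\varepsilon\tau$. Both semigroups preserve order and are nonexpansive in the sup norm. Both preserve concavity. For $\Sigma_\tau$, this holds because $\partial_z\Sigma_\tau Y$ is a Kruzhkov solution, and these preserve monotonicity.

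Let $\mathcal C$ be the set of concave $Y$ for which $Y_*-Y$ is nonnegative and bounded. Such functions have slopes in $[a,b]$. For $Y\in\mathcal C$,
$$Y\le\Sigma_\tau Y\le Y_*,\qquad Y-C\sqrt{\varepsilon\tau}\le P_\tau Y\le Y.$$
The first pair of inequalities holds because $\Theta\ge0$ and the functions $az$ and $bz$ are stationary.

For $0<\tau<1$, the contraction principle gives $Y^\tau\in\mathcal C$ with $Y^\tau=\tau Y_*+(1-\tau)P_\tau\Sigma_\tau Y^\tau$. Using $\Sigma_\tau Y^\tau\ge Y^\tau$ and iterating, we get
$$Y^\tau\ge\tau\sum_{n\ge0}(1-\tau)^nP_{n\tau}Y_*\ge Y_*-C\sqrt\varepsilon .$$
The fixed point equation can be written, in distributions, as
$$\frac\varepsilon2\Lambda_0\Big(\frac1\tau\int_0^\tau P_r\Sigma_\tau Y^\tau dr\Big)=\frac1\tau\int_0^\tau\Theta(\partial_z\Sigma_rY^\tau)\,dr+Y_*-P_\tau\Sigma_\tau Y^\tau .$$
Along a sequence $\tau\to0$, $Y^\tau$ converges locally uniformly to some $Y\in\mathcal C$. So do $\Sigma_rY^\tau$ and $P_r\Sigma_\tau Y^\tau$, uniformly in $r\le\tau$. By concavity, the derivatives converge a.e. Therefore $\frac\varepsilon2\Lambda_0Y=\Theta(Y')+Y_*-Y$. With $U=Y'$ and $\varpi=-Y''\ge0$, this gives
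$$\tfrac\varepsilon2k*\varpi=|\vartheta|(U)+O(\sqrt\varepsilon)\quad\text{a.e.}\tag{4.3}$$

In particular $k*\varpi$ is bounded. Since $k$ is singular at $0$, the measure $\varpi$ has no atoms, and $U$ is uniformly continuous. Concavity and $|Y-Y_*|\le C\sqrt\varepsilon$ give $|U-Y_*'|\le C\varepsilon^{1/4}$ outside $D_1=(-\varepsilon^{1/4},\varepsilon^{1/4})$. So $\vartheta(U)=0$ outside $D_1$ for small $\varepsilon$.

*Step 2: localization.* Let $D$ be open, with $\vartheta(U)=0$ on $\partial D$. We claim that
$$\tfrac\varepsilon2k*(\mathbf 1_D\varpi)=\mathbf 1_D|\vartheta|(U)+O(\sqrt\varepsilon)\quad\text{a.e.}\tag{4.4}$$
This is clear for $s=1$. For $s<1$, the function $k*\varpi$ is lower semicontinuous. So (4.3) gives $\frac\varepsilon2k*\varpi\le C\sqrt\varepsilon$ at every point of $\partial D$, and (4.4) holds there.

Let $(z_1,z_2)$ be a component of $\mathbb R\setminus\partial D$. By monotonicity of $k$, the mass of $\varpi$ outside this interval contributes at most $k*\varpi(z_1)+k*\varpi(z_2)$ to $k*\varpi$ inside it. Infinite endpoints contribute nothing. Since $\mathbf 1_D$ is constant on the interval, (4.4) follows.

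*Step 3: smoothing.* Apply (4.4) to $D_1$ and to $D_2=\{\vartheta(U)>0\}\subset D_1$. Multiply $\mathbf 1_{D_1}\varpi$ and $\mathbf 1_{D_2}\varpi$ by $(b-a)/\varpi(D_1)=1+O(\varepsilon^{1/4})$. Mollify both at a common scale, below $\varepsilon^{1/4}$, on which $U$ oscillates by at most $\varepsilon$.

Call the results $-Y_\varepsilon''$ and $\varpi_\varepsilon$, and normalize by $Y_\varepsilon'(-\infty)=b$ and $Y_\varepsilon(0)=0$. Then $\|Y_\varepsilon'-U\|_\infty\to0$, and (4.2) follows from (4.4). ∎

## 5. Recovery in the weak topology

Write $J^\pm[t_1,t_2]$ for the mass of $J^\pm$ over the time interval $[t_1,t_2]$.

**Proposition 5.1.** *If $I(u)<\infty$, there are $w_\varepsilon\to u$ in $CH^{-1}$ with $\limsup I_\varepsilon(w_\varepsilon)\le J^+[0,T]$.*

The proof occupies this section. Fix $\delta>0$ and put $\lambda=\varepsilon^{1/8}$. Constants may depend on $\delta$ and on the choices in Step 1, but not on $\varepsilon$.

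### Step 1. Selecting finitely many corners

A *layer* is a tuple $(i,a,b,\vartheta,R)$. Here $i$ is an index from Lemma 3.1, $a<b$ are rational, $\vartheta\in C_c((a,b))$ is piecewise affine with rational vertices, and $R\in\mathbb N$. A *configuration* is a finite set of layers with distinct indices. It is *adapted at $t$* if the following conditions hold.

- **(C1)** For each layer, $[a,b]\subset S_i(t)$, $|\theta_i(t,\cdot)-\vartheta|\le\delta$ on $[a,b]$, and $\int_a^b\vartheta^+\le\int_{S_i(t)}\theta_i^+(t,v)\,dv$.
- **(C2)** Whenever $v\in S_i(t)$ and $\theta_i(t,v)>\delta$, there is a layer with index $i$ and $v\in[a,b]$.
- **(C3)** For each layer, $\omega_i\big[h(t,\gamma_i(t)+z)-\ell_i(t)-vz\big]>-Rz^2$ for all $z\ne0$ and $v\in\{a,b\}$.

We check that some configuration is adapted at a.e. $t$. For a.e. $t$, the sum $\mu^J_t(\mathbb T)=\sum_i\int_{S_i(t)}\theta_i^+$ is finite. Also $\theta_i^+(t,\cdot)$ tends to zero at both ends of $S_i(t)$. At a finite end this is Lemma 3.5. At an infinite end it follows from integrability and Lipschitz continuity.

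Suppose $\sup_{S_i(t)}\theta_i>\delta$. Then $\theta_i(t,\cdot)$ takes some value twice. So $\dot\gamma_i(t)$ is a chord slope of $f$, and $\theta_i(t,\cdot)$ is $2L$-Lipschitz. Hence $\int_{S_i(t)}\theta_i^+\ge\delta^2/(2L)$, and there are only finitely many such $i$.

For each of them, choose a rational interval $[a,b]\subset S_i(t)$ slightly larger than the convex hull of $\{v\in S_i(t):\theta_i\ge\delta/4\}$, so that $|\theta_i|<\delta/2$ at $a$ and $b$. Take $\vartheta$ uniformly close to $\operatorname{sgn}(\theta_i)(|\theta_i|-\delta/2)^+$ on $[a,b]$. This gives (C1) and (C2). Condition (C3) holds for small $z$ because $a,b\in S_i(t)$. It holds for all $z\neq0$ when $R$ is large, because $h$ is bounded.

There are countably many configurations. We can therefore partition $[0,T]$ into measurable sets $\mathcal T_0,\dots,\mathcal T_n$ such that, for each $j\ge1$, one configuration $\mathcal C_j$ is adapted at all $t\in\mathcal T_j$, and
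$$\int_{\mathcal T_0}2\sqrt{L\mu_t^J(\mathbb T)}\,dt\le\delta.\tag{5.1}$$
Let $\mathcal C_0$ be empty.

For each layer put $d(v)=\min(v-a,b-v)$. Choose $\zeta>0$ with $\vartheta=0$ on $\{d\le2\zeta\}$. Enlarging $R$, we may assume
$$R>2(|a|+|b|)+2(b-a)^2/\zeta.\tag{5.2}$$
We omit the index $i$ when discussing a single layer.

### Step 2. The control and its cost

For each layer, take $Y_\varepsilon$ and $\varpi_\varepsilon$ from Lemma 4.1, and put
$$Z(t,y)=\omega\,(y-\gamma(t))+\lambda\tfrac{a+b}2.$$
For $t\in\mathcal T_j$, let $\Pi_\varepsilon(t,\cdot)$ be the sum over $\mathcal C_j$ of the periodizations of $\omega\,\varpi_\varepsilon(Z)$. Define $G_\varepsilon=\varepsilon\,k*\Pi_\varepsilon$.

By (4.2), the contribution of one layer to $G_\varepsilon$ on $|y-\gamma(t)|\le1/2$ is
$$2\omega\,\vartheta^+(Y_\varepsilon'(Z))+o(1).\tag{5.3}$$
In particular it is uniformly bounded, and it is $o(1)$ at distances greater than $C\lambda$ from $\gamma(t)$.

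By (4.1), $\frac1{2\varepsilon}\|\partial_yG_\varepsilon\|_{-s}^2\le\frac12\langle\Pi_\varepsilon,G_\varepsilon\rangle$, and the right side is uniformly bounded. At a fixed $t\in\mathcal T_j$, the layers of $\mathcal C_j$ sit at distinct points of $\mathbb T$. Using $\varpi_\varepsilon\le-Y_\varepsilon''$ and (C1), we obtain
$$\tfrac12\langle\Pi_\varepsilon,G_\varepsilon\rangle=\sum_{\mathcal C_j}\int\varpi_\varepsilon\,\vartheta^+(Y_\varepsilon')+o(1)\le\sum_{\mathcal C_j}\int_a^b\vartheta^++o(1)\le\mu_t^J(\mathbb T)+o(1).$$
Fatou's lemma gives
$$\limsup_{\varepsilon\to0}\frac1{2\varepsilon}\int_0^T\|\partial_yG_\varepsilon\|_{-s}^2\,dt\le J^+[0,T].\tag{5.4}$$

Let $f_\kappa$ and $h_{0,\kappa}$ be mollifications of $f$ and $h(0)$ at scale $\kappa$. Let $g=g_{\varepsilon,\kappa}$ solve the semilinear parabolic problem
$$g_t+f_\kappa(g_y)+\tfrac\varepsilon2\Lambda g=\kappa g_{yy}+G_\varepsilon,\qquad g(0)=h_{0,\kappa}.\tag{5.5}$$
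For fixed $\varepsilon$, all space derivatives of $G_\varepsilon$ are bounded. Hence $g$ is Lipschitz in time with values in every Sobolev space. By the maximum principle, $|g|\le C$ uniformly in $\varepsilon$ and $\kappa$.

Put $\kappa_\varepsilon=\varepsilon/(1+\max\|Y_\varepsilon''\|_\infty)$, the maximum being over all layers used. In Steps 3–5 we prove
$$\limsup_{\varepsilon\to0}\ \sup_{0<\kappa\le\kappa_\varepsilon}\|g_{\varepsilon,\kappa}-h\|_\infty\le(T+1)\delta.\tag{5.6}$$
The construction is invariant under reflection, with profiles $Y_\varepsilon(-\cdot)$ and $\varpi_\varepsilon(-\cdot)$. So it suffices to bound $h-g$ from above along an arbitrary sequence $\varepsilon\to0$ with $\kappa\le\kappa_\varepsilon$.

### Step 3. Comparison functions

Let $h_\lambda(t,y)=\max_x[h(t,x)-(y-x)^2/(2\lambda)]$. Then $h\le h_\lambda$, and $h_\lambda\to h$ uniformly. Put
$$N^0(t)=\max_y\,[h_\lambda(t,y)-g(t,y)].$$

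For a peak layer $\alpha$, put $W(z)=Y_\varepsilon(z+\lambda\frac{a+b}2)-\frac\lambda2(ab+\zeta^2)$ and
$$N^\alpha(t)=\max\Big\{h(t,x)-R|x-\gamma(t)|+W(y-x)-g(t,y):\ x\in\mathbb R,\ \tfrac{x-y}\lambda\in[a,b]\Big\}.$$
Since $Y_\varepsilon(z)=\min(az,bz)+O(\lambda^2)$, a direct computation gives
$$W(-\lambda v)=-\tfrac\lambda2v^2+\tfrac\lambda2\big(d(v)^2-\zeta^2\big)+O(\lambda^2),\qquad v\in[a,b].\tag{5.7}$$

For a valley layer $\alpha$, put
$$V(t,y)=\ell(t)-Y_\varepsilon(Z(t,y))-R(y-\gamma(t))^2+r_\varepsilon,\qquad N^\alpha(t)=\max_{y\in\mathbb R}\,[V(t,y)-g(t,y)],$$
where
$$r_\varepsilon=\sqrt\lambda+\sup\{h_\lambda(t,y)-h(t,x):t\in[0,T],\ |x-y|\le\sqrt\lambda\}\longrightarrow0.$$
With $z=y-\gamma(t)$, we have
$$V=\ell+\max(az,bz)-Rz^2+r_\varepsilon+O(\lambda).\tag{5.8}$$

For $0\le j\le n$ define, on all of $[0,T]$,
$$N_j=\max\big(N^0,\ \max_{\alpha\in\mathcal C_j}N^\alpha\big),$$
so that $N_0=N^0$. Each $N_j$ is Lipschitz, and they are bounded uniformly in $\varepsilon$. By (5.7), (5.8) and (C3),
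$$N_j-N_0\to0\quad\text{on }\mathcal T_j.\tag{5.9}$$

We also need a contact inequality. Let $\varphi$ be one of the functions $-(\cdot-x)^2/(2\lambda)$, $W(\cdot-x)$ or $V(t,\cdot)$. Suppose $g(t,\cdot)-\varphi$ attains its minimum over $[y-c\lambda,y+c\lambda]$ at $y$, for a fixed $c>0$. Then $g_y=\varphi'$ and $g_{yy}\ge\varphi''$ at $y$.

For $s<1$, split the integral in (2.1) at $z=c\lambda$. The function $g$ is bounded, and second differences of $\varphi$ with step at most 1 are $O(1/\lambda)$. Hence $\Lambda g(y)\le\Lambda_0\varphi(y)+C\lambda^{-3}$. For $s=1$ this is immediate. Since $\varepsilon\lambda^{-3}\to0$ and $\kappa\|\varphi''\|_\infty\to0$, equation (5.5) gives, for a.e. $t$,
$$-g_t(t,y)\le f(\varphi'(y))+\tfrac\varepsilon2\Lambda_0\varphi(y)-G_\varepsilon(t,y)+o(1)\le C.\tag{5.10}$$

### Step 4. The differential inequality

We claim that $\dot N_j\le C$ a.e. on $[0,T]$, and that
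$$\limsup_{\varepsilon\to0}\dot N_j(t)\le\begin{cases}\delta&\text{for a.e. }t\in\mathcal T_j,\ j\ge1,\\ 2\sqrt{L\mu^J_t(\mathbb T)}&\text{for a.e. }t\in\mathcal T_0,\ j=0.\end{cases}\tag{5.11}$$
Fix $t$ outside a null set, so that all relevant derivatives exist along the sequence and the results of Section 3 apply. We also require $t$ to be a density point of each $E_i$ containing it. In proving (5.11), how small $\varepsilon$ must be may depend on $t$.

**Case 1: $N_j(t)=N^0(t)$.** Let $(x,y)$ maximize $h(t,x)-(y-x)^2/(2\lambda)-g(t,y)$. Put $v=(x-y)/\lambda$ and $q=\dot N_j(t)+g_t(t,y)$. We have
$$h(t',x')\le N_j(t')+\frac{(y-x')^2}{2\lambda}+g(t',y),$$
with equality at $(t,x)$. So $(q,v)\in D^+h(t,x)$, and in particular $|q|\le F$. By (5.10),
$$\dot N_j\le q+f(v)-G_\varepsilon(t,y)+o(1)\le C.$$
On $\mathcal T_0$ we have $G_\varepsilon=0$, so Lemma 3.4 gives (5.11) for $j=0$.

Now let $t\in\mathcal T_j$ with $j\ge1$. Suppose $y$ were within $C\lambda$ of a valley layer $\alpha\in\mathcal C_j$, modulo 1. Then (5.8) and the choice of $r_\varepsilon$ would give $V>h_\lambda$ there. This would imply $N^\alpha>N^0$, which is excluded. So (5.3) gives $G_\varepsilon(t,y)\ge-o(1)$.

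Suppose next that $q+f(v)>\delta$. By Lemma 3.4, $(t,x)$ is a peak. After an integer translation of $(x,y)$, we have $x=\gamma_i(t)$. By (3.1) and Lemma 3.5, $\theta_i(t,v)>\delta$ and $v\in S_i(t)$. By (C2) and (C1), there is a layer $\alpha$ with index $i$ and $\vartheta(v)>0$. Thus $d(v)>2\zeta$, and (5.7) gives $N^\alpha>N^0$, which is again excluded.

Hence $q+f(v)\le\delta$, and $\dot N_j\le\delta+o(1)$.

**Case 2: $N_j(t)=N^\alpha(t)>N^0(t)$ for a peak layer.** Let $(x,y)$ be a maximizer and put $v=(x-y)/\lambda$. Comparing with $N^0$ and using (5.7), we get
$$R|x-\gamma(t)|<\tfrac\lambda2\big(d(v)^2-\zeta^2\big)+O(\lambda^2).$$
So $d(v)\ge\zeta/2$, and (5.2) gives $|x-\gamma(t)|\le\zeta\lambda/2$. The constraint in $N^\alpha$ therefore remains satisfied if $y$ moves by at most $\zeta\lambda/2$, or if $x$ is replaced by $\gamma(t)$. In particular (5.10) applies. Varying only the time gives $\dot N_j\le F+R\operatorname{Lip}\gamma-g_t\le C$.

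Let $t\in\mathcal T_j$. Since $a\in S_i(t)$, we have $h(t,x)\le\ell(t)+a(x-\gamma(t))$ for small $\varepsilon$. By (5.2), $R>|a|+\operatorname{Lip}W$, so maximality forces $x=\gamma(t)$.

For $t'\in E_i$ near $t$,
$$N_j(t')\ge\ell(t')+W(y-\gamma(t'))-g(t',y),$$
with equality at $t'=t$. Put $U=Y_\varepsilon'(Z(t,y))\in[a,b]$. By (F1), $\dot N_j=\dot\ell-U\dot\gamma-g_t$. Since $y\to\gamma(t)$, the other layers contribute $o(1)$ to $G_\varepsilon(t,y)$. Now (5.10), (4.2), (5.3) and (C1) give
$$\dot N_j\le\theta(t,U)+|\vartheta|(U)-2\vartheta^+(U)+o(1)=\theta(t,U)-\vartheta(U)+o(1)\le\delta+o(1).$$

**Case 3: $N_j(t)=N^\alpha(t)>N^0(t)$ for a valley layer.** A maximizer $y$ satisfies $|y-\gamma(t)|\le C$, because $g$ is bounded. Thus $V_y$ is bounded there, and (5.10) gives $\dot N_j=\dot\ell-\dot\gamma V_y-g_t\le C$.

Let $t\in\mathcal T_j$. From $N^\alpha>N^0$ we get $V(t,y)>h(t,y)$. By (5.8) and the strict inequality in (C3), this forces $y\to\gamma(t)$. So $V_y=U+o(1)$, where $U=Y_\varepsilon'(Z(t,y))$. The other layers again contribute $o(1)$. Since $\omega=-1$, we obtain
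$$\dot N_j\le-\theta(t,U)-|\vartheta|(U)+2\vartheta^+(U)+o(1)=\vartheta(U)-\theta(t,U)+o(1)\le\delta+o(1).$$
This proves the claim.

### Step 5. Passing to the limit

By Helly's theorem, along a subsequence each $N_j$ converges pointwise to a function $\bar N_j$. By (5.9), $\bar N_j=\bar N_0$ on $\mathcal T_j$. By (F1), their derivatives agree a.e. there. Also $\bar N_0(0)=0$. So (F2), (5.11) and (5.1) give $\bar N_0\le(T+1)\delta$ on $[0,T]$.

Since $\dot N_0\le C$, evaluating on a fine grid of times gives $\limsup_\varepsilon\sup_tN_0\le(T+1)\delta$. As $h-g\le N_0$, this proves (5.6).

Now fix $\varepsilon$ and let $\kappa\to0$. The energy estimate for the derivative of (5.5) bounds $g_y$ in $L^\infty L^2\cap L^2H^s$. The equation bounds its time derivative in $L^2H^{-2}$. By the Aubin–Lions lemma, a subsequence converges in $L^2(Q)\cap CH^{-1}$ to a solution of
$$w_t+f(w)_y+\tfrac\varepsilon2\Lambda w=\partial_yG_\varepsilon,\qquad w(0)=u_0 .$$
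As in Section 2, $w\in L^2H^s$ and $w_t\in L^2H^{-s}$, so $w\in CL^2$. Call this solution $w_\varepsilon^\delta$. By (5.4) and (5.6),
$$\limsup_{\varepsilon\to0} I_\varepsilon(w^\delta_\varepsilon)\le J^+[0,T],\qquad \limsup_{\varepsilon\to0}\|w^\delta_\varepsilon-u\|_{CH^{-1}}\le(T+1)\delta.$$
A diagonal choice $\delta=\delta(\varepsilon)\to0$ proves Proposition 5.1. ∎

## 6. Proofs of Theorems A and B

The liminf inequality and Theorem A(3) were proved in Section 2. Let $I(u)<\infty$, and take $w_\varepsilon$ from Proposition 5.1.

Apply Lemmas 2.1 and 3.2 on a subinterval, both to $w_\varepsilon$ and to its time reversal. They give
$$\liminf_{\varepsilon\to0}\mathcal A_\varepsilon^\pm(w_\varepsilon;t_1,t_2)\ge J^\pm[t_1,t_2].\tag{6.1}$$
In particular $J^-$ is finite. Combine (6.1) on $[0,\tau]$ and on $[\tau,T]$ with the upper bound in Proposition 5.1. This shows that $\mathcal A^+_\varepsilon(w_\varepsilon;0,\tau)\to J^+[0,\tau]$ for every $\tau$.

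By (2.3), $w_\varepsilon(\tau)\rightharpoonup u(\tau)$ in $L^2$. So (2.2) and (6.1) yield
$$\tfrac12\|u(\tau)\|_{L^2}^2\le\limsup_{\varepsilon\to0}\tfrac12\|w_\varepsilon(\tau)\|_{L^2}^2\le\tfrac12\|u_0\|_{L^2}^2+J^+[0,\tau]-J^-[0,\tau].\tag{6.2}$$

**Equality holds in (6.2).** By (6.2), $u\in L^\infty L^2$. Test $\varrho_u$ with $\chi(t)\phi(v)$, where $\chi$ and $\phi$ are smooth cutoffs with values in $[0,1]$ and $\int|\chi'|\le2$. Let $\eta''=\phi$ and $\eta(0)=\eta'(0)=0$. Since the mean is conserved,
$$|\langle\varrho_u,\chi\phi\rangle|=\Big|\int_Q\chi'\,\eta(u)\Big|\le\sup_t\|u(t)\|_{L^2}^2.$$
As $\varrho_u^+$ is finite, letting $\chi,\phi\uparrow1$ shows that $\varrho_u^-$ is finite.

Thus the time reversal of $u|_{[0,\tau]}$ has finite cost, for the flux $-f$ and the datum $u(\tau)\in L^2$. Applying (6.2) to it gives
$$\tfrac12\|u_0\|_{L^2}^2\le\tfrac12\|u(\tau)\|_{L^2}^2+J^-[0,\tau]-J^+[0,\tau].$$
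So equality holds throughout (6.2).

**Strong convergence.** It follows that $\|u(\tau)\|_{L^2}$ is continuous. Since $u$ is weakly continuous, $u\in CL^2$. It also follows that $\|w_\varepsilon(\tau)\|_{L^2}\to\|u(\tau)\|_{L^2}$. By (2.2), $\mathcal A_\varepsilon^-(w_\varepsilon;0,\tau)\to J^-[0,\tau]$.

The functions $\tau\mapsto\mathcal A^\pm_\varepsilon(w_\varepsilon;0,\tau)$ are monotone and have continuous limits, so they converge uniformly. By (2.2), the norms converge uniformly too. Hence, whenever $\tau_\varepsilon\to\tau$, we have $w_\varepsilon(\tau_\varepsilon)\rightharpoonup u(\tau)$ with convergence of norms. Therefore $w_\varepsilon\to u$ in $CL^2$, and in particular in $\mathcal X$.

**Conclusion.** The liminf inequality, Proposition 5.1 and Lemma 3.2 give
$$I(u)\le\liminf I_\varepsilon(w_\varepsilon)\le\limsup I_\varepsilon(w_\varepsilon)\le J^+[0,T]\le\varrho_u^+(Q\times\mathbb R)=I(u).$$
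This proves Theorem A(2). The limsup inequality is trivial when $I(u)=\infty$, so Theorem A(1) follows.

Finally, $J^+\le\varrho_u^+$ and the two measures have the same mass, so $J^+=\varrho_u^+$. Time reversal gives $J^-=\varrho_u^-$. Lemma 3.5, applied to $u$ and to its time reversal, shows that $\theta_i$ vanishes at the finite endpoints of $S_i(t)$. This proves Theorem B, with $c_i=\dot\ell_i$. ∎
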